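# Positive solitary waves of coupled Schrödinger systems are determined by their masses

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the positive solitary waves of attractive cubic Schrödinger systems on the line, in the plane, and in a planar harmonic trap. The number of components, the coupling constants and the frequencies are arbitrary. Every such wave is a nondegenerate global energy minimizer, and it is determined up to symmetries by the masses of its components. On the line and in the trap, every such wave is orbitally stable. In particular, all single-hump vector solitons are stable, as conjectured by Yang. For the NLS–KdV system of Albert and Bhattarai we prove uniqueness and stability of individual ground states in an explicit range of couplings, and we show that uniqueness fails for weak coupling. The main tool is a sum-of-squares formula for the constrained second variation.

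## 1. Introduction

Concentration-compactness shows that the *set* of energy minimizers with prescribed masses is stable. For systems it leaves three questions open. Is this set a single wave? Does every positive solitary wave belong to such a set? Is each wave stable by itself?

### Setting

We consider
$$i\partial_t\Psi_j+\Delta\Psi_j-U_j\Psi_j+\partial_jG(|\Psi_1|^2,\dots,|\Psi_N|^2)\Psi_j=0,\qquad x\in\mathbb R^d. \tag{1}$$
This system conserves the masses $m_j=\|\Psi_j\|_2^2$ and the energy
$$E(v)=\int\sum_j\big(|\nabla v_j|^2+U_j|v_j|^2\big)-G(|v_1|^2,\dots,|v_N|^2).$$
The energy space is $X=\{v\in H^1:\sum_j\int U_j|v_j|^2<\infty\}$. Standing waves $\Psi_j=e^{i\lambda_jt}u_j$ satisfy
$$-\Delta u_i+U_iu_i+\lambda_iu_i=f_i(u):=V_iu_i,\qquad V_i=\partial_iG(\rho),\quad \rho_i=u_i^2. \tag{2}$$
A *positive solution* is a $u\in X$ with all $u_i>0$ that solves (2) for some $\lambda\in\mathbb R^N$. The frequencies $\lambda_i$ are not prescribed.

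Throughout, $G\ne0$ is a finite sum of monomials
$$R_\nu=c_\nu\prod_i\rho_i^{a_{\nu i}},\qquad c_\nu>0,\qquad n_\nu=\sum_i a_{\nu i}.$$
Two indices are *adjacent* if they occur in a common monomial. We assume that the resulting graph is connected; otherwise the system splits. We treat four cases.

* **I (line).** $d=1$, $U=0$, every $a_{\nu i}\in\{0\}\cup[1,\infty)$, and $1<n_\nu<3$.
* **II (plane).** $d=2$, $U=0$, and $G=\frac12\sum\beta_{ij}\rho_i\rho_j$ with $\beta_{ij}=\beta_{ji}\ge0$.
* **III (trap).** As in II, but $U_i=\gamma_i|x|^2$ with $\gamma_i>0$.
* **IV (NLS–KdV).** $d=1$, $U=0$, $u=(\phi,\psi)$, and
$$G=\tfrac{2\tau_1}{q+2}\rho_1^{1+q/2}+\tfrac{\tau_2}{3}\rho_2^{3/2}+\alpha\rho_1\rho_2^{1/2},\qquad \alpha,\tau_2>0,\quad\tau_1\ge0,\quad1\le q<4.$$

Case I includes all attractive cubic systems, and more generally $f_i=\sum_j\beta_{ij}u_j^pu_i^{p-1}$ with $2\le p<3$.

For a positive solution, put
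$$\mathcal H_i=-\Delta+U_i+\lambda_i,\qquad L=\operatorname{diag}(\mathcal H_i)-Df(u),\qquad Q(\xi)=\langle L\xi,\xi\rangle,$$
$$\mathcal T=\Big\{\xi\in X\text{ real}:\int u_i\xi_i=0\text{ for all }i\Big\}.$$
We call $u$ *nondegenerate* if $Q\ge0$ on $\mathcal T$ and $Q$ vanishes there only on the span of the symmetry generators. These are the derivatives $\partial_{x_l}u$ when $U=0$, together with $\Lambda u=u+x\cdot\nabla u$ in case II. The *orbit* $\mathcal O$ of $u$ is generated by the $N$ phase rotations and, when $U=0$, by translations.

### Results

Below, $m\in(0,\infty)^N$.

**Theorem 1.** *In case I, for every $m$ there is exactly one positive solution with masses $m$, up to translation. It is nondegenerate, and its orbit is the set of all minimizers of $E$ with masses $m$. It is orbitally stable: solutions of (1) starting sufficiently near $\mathcal O$ satisfy*
$$\sup_t\operatorname{dist}_X(\Psi(t),\mathcal O)\le C\operatorname{dist}_X(\Psi(0),\mathcal O). \tag{3}$$

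In the plane, define the sharp Gagliardo–Nirenberg constant
$$\mathcal C(m)=\sup\Big\{\frac{\int G(|v_1|^2,\dots,|v_N|^2)}{\int|\nabla v|^2}:\ 0\ne v\in H^1,\ \|v_i\|_2^2\le m_i\Big\}. \tag{4}$$
It is positive, finite, and homogeneous of degree one in $m$.

**Theorem 2.** *In case II, a positive solution with masses $m$ exists if and only if $\mathcal C(m)=1$. It is nondegenerate, and it is unique up to translations and the dilations $u\mapsto ru(r\,\cdot)$. Up to these symmetries and phases, it is the only optimizer in (4).*

**Theorem 3.** *In case III, a positive solution with masses $m$ exists if and only if $\mathcal C(m)<1$. It is unique and nondegenerate, its orbit is the set of all minimizers of $E$ with masses $m$, and (3) holds.*

In case IV, (2) is the profile equation for solitary waves of
$$i\Phi_t+\Phi_{xx}+\tau_1|\Phi|^q\Phi=-\alpha\Phi v,\qquad v_t+v_{xxx}+\tau_2vv_x=-\tfrac\alpha2(|\Phi|^2)_x. \tag{5}$$
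This system conserves $E$ (with $\rho_2^{1/2}$ read as $v$), the mass $\|\Phi\|_2^2$, and the momentum $\int v^2+\operatorname{Im}\int\Phi\bar\Phi_x$. Let $\mathcal F$ be the set of ground states, that is, minimizers of $E$ with given mass $m_1>0$ and momentum $P\in\mathbb R$. Orbits are now generated by translations and the phase of $\Phi$.

**Theorem 4.** *Consider case IV.*

*(a) If $6\alpha\ge\tau_2$, then for every $(m_1,m_2)$ there is exactly one positive solution with these masses, up to translation. It is nondegenerate, and its orbit is the set of all minimizers of $E$ with these masses.*

*(b) If $6\alpha\ge\tau_2$, or if $\tau_1=0$ and $\alpha>0$ is arbitrary, then every $\mathcal F$ is a finite union of orbits, and each of these orbits is stable under (5).*

Some restriction on $\alpha$ in (a) is necessary. Also, the lower bound $1$ on the exponents in case I is sharp.

**Theorem 5.** *Let $d=1$, $U=0$ and $G=\beta\rho_2^{3/2}+\alpha\rho_1\rho_2^{r/2}$, with $\beta>0$ and $1\le r<2$. For every sufficiently small $\alpha>0$ there is an $m_1$ such that $E$ has two distinct even positive minimizers with masses $(m_1,1)$.*

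The value $r=1$ gives case IV with $\tau_1=0$.

### Previous results

For coupled NLS on the line, Yang [Y] conjectured from numerical evidence that single-hump vector solitons are stable; see the account in [MMP]. That paper also raises the uniqueness of ground states, and asks whether they are at least isolated. Stability of individual waves was proved for explicit waves with proportional components [O, NW1, MMP]. The criterion of [PK] requires information on the frequency–mass map that was not available in general. For arbitrary masses, stability of the set of minimizers was proved in [NW2, LNW]. Guo, Luo and Wei [GLW] classified all solutions in the integrable case, where all $\beta_{ij}$ are equal.

At fixed frequencies, uniqueness for two components is known for small coupling [I]. At equal frequencies it is known by work of Wei and Yao [WY] and the recent solution of Sirakov's conjecture [CLWY]. For trapped planar condensates, existence thresholds for minimizers are studied in [GS, GZZ, GLWZ, PZZZ]. The uniqueness results for attractive mixtures that I know of are perturbative [GZZ, GLWZ].

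For (5), Albert and Bhattarai [AB], extending [AA], proved existence of minimizers and stability of the set $\mathcal F$. Individual waves were treated for an explicit family [C] and in perturbative regimes [An, HP].

To my knowledge, uniqueness, nondegeneracy, minimality and individual stability of *all* positive solutions, for general couplings and masses, are new even for two cubic equations on the line. Theorems 4 and 5 are also new to my knowledge. I do not settle Theorem 4(b) when $\tau_1>0$ and $6\alpha<\tau_2$, and I do not treat the higher KdV powers allowed in [AB].

### Method

We write a mass-preserving perturbation as an infinitesimal transport of each density, in the spirit of [McC]. Convexity in mass coordinates has recently been used for scalar equations; see [JZZ]. In a system the components are transported differently, and the interaction terms have no evident sign.

The new idea is to attach a weighted mean displacement to each monomial. Measured against these means, the second variation becomes a sum of squares (Section 3). Uniqueness then follows by continuation, a strategy familiar from [FL].

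## 2. Preliminaries

We use two standard facts, valid for $d\le2$.

* **Liouville:** a nonnegative superharmonic function on $\mathbb R^d$ is constant.
* **Binding:** if $V\ge0$ is bounded and $V\not\equiv0$, then $\int|\nabla\varphi|^2-V\varphi^2<0$ for some $\varphi\in C_c^\infty$.

**Lemma 6.** *In cases I–IV, a positive solution is smooth and decays exponentially, together with its first two derivatives. Each $\mathcal H_i$ is coercive. After a translation (none in case III), all $u_i$ are radial, with $\partial_ru_i<0$ for $r>0$.*

*Proof.* If $U=0$, Liouville gives $\lambda_i>0$. In case III, testing (2) with the ground state of $-\Delta+U_i$ shows that $\mathcal H_i>0$. On $[0,\infty)^N$ the map $f$ is $C^1$ and nondecreasing in each variable. Moreover $|Df(v)|\le C|v|^\delta$ on bounded sets, for some $\delta>0$. Smoothness and decay follow from elliptic regularity and comparison.

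For symmetry we use moving planes (compare [BS]). Let the superscript $\mu$ denote reflection in $\{x_1=\mu\}$, with $\mu>0$ in case III. On $\Sigma_\mu=\{x_1>\mu\}$, the difference $z=u-u^\mu$ satisfies
$$\mathcal H_iz_i=f_i(u)-f_i(u^\mu)-(U_i-U_i^\mu)u_i^\mu\le f_i(u)-f_i(\min(u,u^\mu))\le C|u|^\delta|z^+|.$$
Testing with $z_i^+$ and using $H^1\subset L^4$ shows that $z^+=0$ whenever $\int_{\Sigma_\mu\cap\{z^+\ne0\}}|u|^{2\delta}$ is small. This holds for large $\mu$. By dominated convergence it also holds near any $\mu$ at which all $z_i<0$.

If $z\le0$, the strong maximum principle and connectedness show that either all $z_i<0$ or $z\equiv0$. The latter is impossible in case III. So the plane moves until it reaches a plane of symmetry or, in case III, the origin. Apply this in every direction. Hopf's lemma gives $\partial_ru_i<0$. ∎

## 3. The second variation

**Proposition 7.** *Every positive solution in cases I–III, and in case IV with $6\alpha\ge\tau_2$, is nondegenerate.*

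The form $Q$ splits into a radial and a nonradial part. The radial part is the main issue.

### 3.1. Notation

For $d=1$ put $s=|x|$ and $\omega=1$. For $d=2$ put $s=|x|^2/4$ and $\omega=s$. On radial functions, $\Delta=\partial_s\omega\partial_s$ and $dx=c_d\,ds$. Smooth radial functions are smooth in $s\ge0$. Through §3.4, primes denote $d/ds$, and integrals are over $(0,\infty)$ unless limits are shown. Set
$$k_i=-u_i'/u_i,\qquad\kappa_i=\omega k_i,\qquad W_i=\int_s^\infty\rho_ik_i^2.$$
Then $k_i>0$ for $s>0$, and $\kappa_i(0)=0$.

Fix a monomial $R$ with exponent vector $a$ and degree $n$, and omit the index $\nu$. Define
$$T_i=\int_s^\infty2a_ik_iR,\qquad\theta_i=\frac{T_i}R,\qquad b_i=a_i-\theta_i,\qquad A_i=b_iR,$$
$$M_{ij}=\rho_i\rho_j\,\partial_i\partial_jR=(a_ia_j-a_i\delta_{ij})R.$$
Since $R'=-2(a\cdot k)R$, we have $\theta_i\ge0$, $\sum\theta_i=1$ and $\sum b_i=n-1$. Also
$$A_i'=-2\sum_jM_{ij}k_j=\rho_i(\partial_iR)'. \tag{6}$$
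If $a_i=0$, then $A_i=0$. If $a_i\ge1$, then $A_i>0$, because either $\theta_i<1$ or $a_i=n>1$.

Equation (2) reads $\kappa_i'-\omega k_i^2=V_i-U_i-\lambda_i$. Differentiating gives
$$\rho_i(V_i-U_i)'=(\rho_i\kappa_i')'+\omega'\rho_ik_i^2.$$
Put $A_{0i}=\int_s^\infty\rho_iU_i'\ge0$. Integrating from $s$ to $\infty$ and using (6), we obtain
$$\Pi_i:=\rho_i\kappa_i'-\omega'W_i=A_{0i}+\sum_\nu A_{\nu i}. \tag{7}$$

In case IV, the only weight whose sign is in doubt is $A:=A_2$ for $R=\alpha\phi^2\psi$. Here (6) and (7) give
$$A'=-\tfrac R2(2k_1-k_2),\qquad k_1'=\tfrac{q\tau_1}{q+2}\phi^q+\tfrac\alpha2\psi-\frac A{\phi^2},\qquad k_2'=\tfrac{\tau_2}6\psi+\frac A{\psi^2}. \tag{8}$$
Hence
$$-\Big(\frac{2A'}R\Big)'+\Big(\frac2{\phi^2}+\frac1{\psi^2}\Big)A=\Big(\alpha-\frac{\tau_2}6\Big)\psi+\frac{2q\tau_1}{q+2}\phi^q,\qquad A'(0)=A(\infty)=0. \tag{9}$$
If $6\alpha\ge\tau_2$, then $A$ has no negative minimum. Thus **all $A_{\nu i}$ are nonnegative** under the hypotheses of Proposition 7, and $\Pi_i>0$.

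### 3.2. Two identities

Let $\xi\in\mathcal T$ be radial, smooth and compactly supported. Define the displacements $H_i$ and related quantities by
$$H_i=\frac2{\rho_i}\int_0^su_i\xi_i,\qquad h_i=H_i',\qquad w_i=\frac{\xi_i}{u_i}=\frac{h_i}2-k_iH_i.$$
Then $H_i(0)=0$. The constraints say exactly that each $H_i$ vanishes for large $s$. The usual ground-state substitution gives
$$c_d^{-1}Q(\xi)=\int\sum_i\omega\rho_iw_i'^2-2\sum_{\nu,i,j}M_{\nu ij}w_iw_j. \tag{10}$$

We write $\simeq$ for equality up to the derivative of a function that vanishes at $0$ and for large $s$. Put
$$\mathcal B_i[A]=Ah_i^2+A'(h_iH_i-k_iH_i^2).$$
This expression is linear in $A$.

**Lemma 8.** *For each component (index omitted), $\omega\rho w'^2\simeq\mathcal K+\mathcal B[\Pi]$, where*
$$\mathcal K=\begin{cases}\frac14\rho h'^2+\frac12\Pi h^2,&d=1,\\[2pt] \frac14s\rho h'^2-(\rho k-2W)\,\eta h',\quad\eta=sh-H,&d=2.\end{cases}$$

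*Proof.* Let $Z=(kH^2)'-Hh'$. Then $w'^2=(\frac12h'-kh)^2+k'Z$. Integrating by parts,
$$\omega\rho w'^2\simeq\tfrac14\omega\rho h'^2+\tfrac12\rho\kappa'h^2+\omega\rho k'Z,\qquad\mathcal B[\Pi]\simeq\Pi Z.$$
For $d=1$ we have $\Pi=\rho k'$, which finishes the proof.

For $d=2$ we have $s\rho k'-\Pi=W-\rho k$, and
$$(W-\rho k)(kH^2)'\simeq\tfrac12(\rho k^2)'H^2\simeq W'Hh\simeq-W(h^2+Hh').$$
Put $B=\rho k-2W$, so that $(sB)'=\rho\kappa'-2W$. Then
$$s\rho w'^2-\mathcal B[\Pi]\simeq\tfrac14s\rho h'^2+\tfrac12(sB)'h^2+BHh'\simeq\mathcal K.\qquad∎$$

The next identity is the key step. For a fixed monomial, define
$$\bar H=\sum_i\theta_iH_i,\qquad e_i=H_i-\bar H,\qquad\zeta_i=h_i-2k_ie_i.$$

**Lemma 9.** *For each monomial,*
$$\sum_i\mathcal B_i[A_i]-2\sum_{i,j}M_{ij}w_iw_j\simeq\sum_iA_i(k_i'e_i^2-h_i'e_i)+R\,\mathfrak q,$$
*where*
$$2\mathfrak q=\Big[\sum b_ih_i^2-(b\cdot h)^2\Big]+\sum b_i(h_i-\zeta_i)^2+\big(b\cdot(h-\zeta)\big)^2+\Big[\sum\theta_i\zeta_i^2-(\theta\cdot\zeta)^2\Big]. \tag{11}$$

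*Proof.* At fixed $s$, regard the left side as a polynomial in $(H,h)$. Its derivative under a common shift of all $H_i$, with $h$ fixed, is $2\sum A_i'w_i+4\sum M_{ij}w_ik_j$. This vanishes by (6). So the left side equals
$$\sum_i\big[A_ih_i^2+A_i'(h_ie_i-k_ie_i^2)\big]-\tfrac12\sum M_{ij}\zeta_i\zeta_j.$$
Integrating the $A_i'$ terms by parts turns this into
$$\sum A_i(k_i'e_i^2-h_i'e_i)+\sum A_i(h_i^2-\zeta_ie_i')-\tfrac12\sum M_{ij}\zeta_i\zeta_j.$$
Differentiating $\sum T_ie_i=0$ gives
$$\bar H'=\theta\cdot h-2\sum a_ik_ie_i=a\cdot\zeta-b\cdot h.$$
Since $e_i'=h_i-\bar H'$, the last two sums equal $R$ times
$$\sum b_i(h_i^2-h_i\zeta_i)+(b\cdot\zeta)(a\cdot\zeta-b\cdot h)-\tfrac12(a\cdot\zeta)^2+\tfrac12\sum a_i\zeta_i^2.$$
Substituting $a=b+\theta$ gives (11). ∎

Since $U_i'$ is constant, $\mathcal B_i[A_{0i}]=A_{0i}h_i^2-\frac12U_i'(\rho_iH_i^2)'\simeq A_{0i}h_i^2$. Combining this with (7), (10) and the two lemmas,
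$$c_d^{-1}Q(\xi)=\int\sum_i(\mathcal K_i+A_{0i}h_i^2)+\sum_{\nu,i}A_{\nu i}(k_i'e_{\nu i}^2-h_i'e_{\nu i})+\sum_\nu R_\nu\mathfrak q_\nu. \tag{12}$$

### 3.3. The line

By (7), $k_i'>0$ and $\frac14\rho_ih_i'^2=\sum_\nu A_{\nu i}h_i'^2/(4k_i')$. These terms complete the middle sum in (12) to
$$\sum_{\nu,i}A_{\nu i}k_i'\Big(e_{\nu i}-\frac{h_i'}{2k_i'}\Big)^2\ge0.$$
The last three terms in (11) are nonnegative, and $(b\cdot h)^2\le(n-1)\sum b_ih_i^2$ by Cauchy–Schwarz. Adding the terms $\frac12\Pi_ih_i^2$ and using $c_1=2$, we obtain
$$Q(\xi)\ge\sum_{\nu,i}(3-n_\nu)\int A_{\nu i}h_i^2. \tag{13}$$

Our test functions are dense among the radial elements of $\mathcal T$. Convergence in $X$ implies convergence of $H_i$ in $H^2_{\rm loc}(0,\infty)$. By Fatou's lemma, (13) holds for all radial $\xi\in\mathcal T$. So $Q(\xi)>0$ unless $\xi=0$.

### 3.4. The plane

Now $k_i'$ may be negative. Two Hardy-type estimates compensate for this.

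**First estimate.** For each monomial,
$$\int R\mathfrak q\ge\sum_i\int\frac{2k_i}sA_ie_i^2. \tag{14}$$
Both sides vanish for $R=c\rho_i^2$. For $R=c\rho_1\rho_2$ we have $b_1=\theta_2$ and $b_2=\theta_1$. Put
$$D=H_1-H_2,\qquad y_i=k_ie_i,\qquad Y=y_1-y_2,\qquad S=b_1b_2R=\frac{A_1A_2}{A_1+A_2}.$$
Then $e_1=b_1D$ and $e_2=-b_2D$, so $Y=(b_1k_1+b_2k_2)D$. By (6), $S'=-2R(b_1^2k_1+b_2^2k_2)$.

Using $(b\cdot y)^2+b_1b_2Y^2=\sum b_iy_i^2$, formula (11) becomes
$$R\mathfrak q=S(D'^2-2D'Y)+4\sum A_iy_i^2.$$
Therefore
$$R\mathfrak q-\Big(\frac{SD^2}s\Big)'=S\Big(D'-Y-\frac Ds\Big)^2+\Big[4\sum A_iy_i^2-SY^2\Big]+\frac2s\sum A_ik_ie_i^2.$$
The bracket is nonnegative, and $D=O(s)$ at $0$. This proves (14).

**Second estimate.** Fix a component and let a dot denote $s\,d/ds$. Put
$$\varpi=\frac{s\Pi}\rho,\qquad\ell=\frac{sW}\rho,\qquad g=\frac{\varpi+\kappa}{s^2}.$$
By (7), $\dot\kappa=\varpi+\ell>0$. Consequently
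$$0<g\le\frac{\dot\kappa+\kappa}{s^2}=k'+\frac{2k}s. \tag{15}$$
We have $\rho k^2=-\frac{\kappa^2}{1+2\kappa}(\rho/s)'$. Since $\kappa$ increases, integration gives $\ell\ge\kappa^2/(1+2\kappa)$. Hence
$$\chi:=\frac\rho{s^3}\Big(\ell-\frac{\kappa^2}{(1+\kappa)^2}\Big)>0.$$
We claim that
$$\int\mathcal K\ge\int\frac{\Pi h'^2}{4g}+\chi\eta^2. \tag{16}$$

Since $\dot\eta=s^2h'$,
$$4\mathcal K-\frac{\Pi h'^2}g=\frac\rho{s^3}\Big[\frac\kappa{\kappa+\varpi}\dot\eta^2-4(\kappa-2\ell)\eta\dot\eta\Big].$$
Let $z=2\kappa/(1+\kappa)$, and add the derivative of $\rho s^{-2}(2\kappa-4\ell-z)\eta^2$. There is no boundary term, because $\eta=O(s^2)$ at $0$. Using $\dot\ell=(1+2\kappa)\ell-\kappa^2$, the bracket becomes
$$\frac\kappa{\kappa+\varpi}\dot\eta^2-2z\eta\dot\eta+(2\dot\kappa-\dot z+4\ell)\eta^2.$$
The first two terms together are at least $-z^2(1+\varpi/\kappa)\eta^2$. Moreover
$$2\dot\kappa-\dot z=\frac{2\kappa(2+\kappa)}{(1+\kappa)^2}\,\dot\kappa\ge\frac{z^2\varpi}\kappa.$$
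So the bracket is at least $(4\ell-z^2)\eta^2$, which proves (16).

**Conclusion.** Insert (14)–(16) into (12) and use (7):
$$c_2^{-1}Q(\xi)\ge\int\sum_i(\chi_i\eta_i^2+A_{0i}h_i^2)+\sum_{\nu,i}A_{\nu i}g_i\Big(e_{\nu i}-\frac{h_i'}{2g_i}\Big)^2. \tag{17}$$
As before, this extends to all radial $\xi\in\mathcal T$.

Suppose $Q(\xi)=0$. Then $\eta_i=0$, so $H_i=C_is$. The last sum forces $C_i=C_j$ for adjacent indices, so $\xi$ is a multiple of $\Lambda u$. In case III we have $A_{0i}>0$, and therefore $\xi=0$.

### 3.5. Nonradial perturbations

Consider an angular mode $l\ge1$ if $d=2$, or an odd function (with $l=1$) if $d=1$. Write its radial profile as $\varphi_iz_i$, where $\varphi_i=-\partial_ru_i>0$. Suppose first that the profile has compact support in $r>0$. Differentiating (2) shows that $Q$ is a positive multiple of
$$\int_0^\infty\Big[\sum_i\varphi_i^2\Big((\partial_rz_i)^2+\frac{l^2-1}{r^2}z_i^2\Big)+\sum_i(\partial_rU_i)u_i\varphi_iz_i^2+\sum_{i<j}\partial_jf_i\,\varphi_i\varphi_j(z_i-z_j)^2\Big]r^{d-1}dr.$$
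By density and Fatou's lemma, this expression gives a lower bound for general profiles. It is nonnegative. It vanishes for a nonzero profile only if $l=1$, $U=0$, and all $z_i$ equal one constant. These are the translations. Proposition 7 is proved. ∎

## 4. Uniqueness

In this section, case IV includes the assumption $6\alpha\ge\tau_2$. We deform $G=G_0$ through a family $G_t$, $0\le t\le1$.

* **I.** Take $G_t=(1-t)G+\frac t2(\sum\rho_i)^2$.
* **II.** Take $\beta_{ij}(t)=(1-t)\beta_{ij}+t\max_{k,l}\beta_{kl}$.
* **III.** Take $G_t=(1-t)G$.
* **IV.** Move $(\tau_1,\tau_2)$ linearly to $(0,6\alpha)$.

In cases I, III and IV, we solve (2) and $\|u_i\|_2^2=m_i$ for $(u,\lambda)\in X_{\rm rad}\times\mathbb R^N$. In case II we add an unknown $\mu>0$ and impose $\|u_i\|_2^2=\mu m_i$. There we also fix the dilation by requiring $\sum\lambda_i=1$.

**Step 1: uniqueness at $t=1$.** In cases I and II, the $u_i$ are positive eigenfunctions of one Schrödinger operator, so they are proportional. The system reduces to the scalar cubic equation. Its positive solutions are explicit for $d=1$, and unique up to symmetries for $d=2$ by Kwong's theorem [K]. The constraints determine the remaining constants. In case III, the $u_i$ are Gaussians.

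In case IV, (9) gives $A\equiv0$. By (8), $\phi^2/\psi$ is constant and $(\log\psi)''=-\alpha\psi$. Thus $\psi=2\alpha^{-1}c^2\operatorname{sech}^2(cx)$, and the masses determine both constants.

**Step 2: local continuation.** The equations define a $C^1$ map whose derivative is Fredholm of index zero. In cases I, III and IV, a kernel element $(\xi,\delta\lambda)$ satisfies $\xi\in\mathcal T$ and $L\xi=-(\delta\lambda_i\,u_i)_i$. Hence $Q(\xi)=0$, and the kernel is trivial by Proposition 7. At the linear endpoint of case III this is immediate.

In case II we have $L\Lambda u=-2(\lambda_iu_i)_i$ and $\int u_i\Lambda u_i=0$. Pairing the linearized equation with $\Lambda u$ gives $\delta\mu\sum\lambda_im_i=0$. So $\xi\in\mathcal T$, and Proposition 7 gives $\xi=c\Lambda u$ and $\delta\lambda=2c\lambda$. The normalization forces $c=0$.

The implicit function theorem now gives a unique local $C^1$ branch in $t$. It remains positive. Indeed, $-\lambda_i$ is the simple, isolated lowest eigenvalue of $-\Delta+U_i-V_i$, and this persists under small perturbations. For $\psi$ in case IV, use instead
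$$\psi=\tfrac12(-\partial_x^2+\lambda_2)^{-1}(\tau_2\psi^2+\alpha\phi^2).$$

It remains to show that a branch on $[0,t_*)$, with $0<t_*\le1$, converges along a sequence $t_n\uparrow t_*$ to a positive solution. Then every branch extends to $t=1$. Branches that meet coincide, so Step 1 gives uniqueness at $t=0$.

**Step 3: a compactness criterion for $U=0$.** Suppose $u^n$ is bounded in $H^1$, $\lambda^n$ is bounded, and the masses are bounded below. The $u^n$ are radial and decreasing. So a subsequence converges in $L^p$, $2<p<\infty$, to a solution $u\ge0$, and the nonlinear terms converge in $L^2$. We claim that if $u\ne0$, then $u$ is positive and the convergence holds in $H^2$. There are three implications.

* If $u_i\ne0$, then $\lambda_i>0$ by Liouville, and $u_i>0$.
* If $\lambda_i>0$, then $u_i^n=(-\Delta+\lambda_i^n)^{-1}f_i(u^n)$ converges in $H^2$. In particular $u_i\ne0$.
* If $V_j\not\equiv0$, then $\lambda_j>0$ by binding, because $-\lambda_j^n=\inf\operatorname{spec}(-\Delta-V_j^n)$.

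In case I the claim follows from $V_j\ge t_*\sum\rho_i$. In case II it follows from connectedness. In case IV, $u\ne0$ forces $\psi\ne0$, and we apply the last implication with $j=1$.

**Step 4: bounds.** Write $K=\int|\nabla u|^2$.

*Cases I and IV.* The virial identity and the Gagliardo–Nirenberg inequality give
$$2K=\sum_\nu(n_\nu-1)\int R_\nu\le C\sum_\nu K^{(n_\nu-1)/2}.$$
So $K$ is bounded, and testing (2) with $u_i$ bounds $\lambda$.

Near $t_*$, (7) gives $k_i'\ge c\rho_i^{n-1}$. Here $n=2$ in case I, while $i=2$ and $n=3/2$ in case IV. Multiplying by $2k_i$ and integrating gives $k_i^2\ge c(\rho_i(0)^{n-1}-\rho_i^{n-1})$. Hence
$$m_i=\int_0^{\rho_i(0)}\frac{d\rho_i}{k_i}\le C\rho_i(0)^{(3-n)/2}.$$
Convergence on the line is locally uniform, so the limit is nonzero.

*Case II.* The Pohozaev identities give $K=\int G_t=\mu\sum\lambda_im_i$. In particular $E_t(u)=0$. Differentiating this along the branch yields
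$$\frac{d\mu}{dt}\sum\lambda_im_i=-\int\partial_tG_t\le0.$$
Also $K=\int G_t\le C\mu K$. So $\mu$, $K$ and $\int G_t$ lie between positive constants, and the $L^4$ limit is nonzero.

*Case III.* Let $f$ be the nonlinearity of the original $G$, and let $\xi=du/dt\in\mathcal T$. Differentiating the equation and pairing with $\xi$ gives $Q(\xi)=-\langle f(u),\xi\rangle$. Therefore
$$\frac d{dt}\int G(\rho)=-2Q(\xi)\le0,\qquad\frac d{dt}E_t(u)=\int G(\rho).$$
So $u$ is bounded in $X$, and $\lambda$ is bounded. The embeddings $X\subset L^p$, $2\le p<\infty$, are compact. A subsequence therefore converges to a nonnegative solution with masses $m$, which is positive. The equation gives convergence in $X$.

This proves uniqueness in Theorems 1, 3 and 4(a). In case II it proves more: two positive solutions with *proportional* mass vectors agree up to translation and dilation.

## 5. Existence, minimality and stability

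Let $\mathcal M=\{v\in X:\|v_i\|_2^2\le m_i\text{ for all }i\}$. When $U=0$, symmetric decreasing rearrangement does not increase $K$ and does not decrease any $\int R_\nu$.

**Case I.** Rearrangement, subcriticality and the $L^p$ compactness used above give a minimizer $u\ge0$ of $E$ on $\mathcal M$. Let $J=\{j:\|u_j\|_2^2<m_j\}$. For $j\in J$ we have $-\Delta u_j\ge0$, so $u_j=0$. The other components are positive.

Suppose $J\ne\emptyset$. For $j\in J$, replace $u_j$ by $\sqrt{m_j\varepsilon}\,\varphi(\varepsilon x)$, where $\varphi$ is a normalized Gaussian. This costs $O(\varepsilon^2)$ in kinetic energy. A monomial of degree $n$ that meets $J$ gains at least $c\varepsilon^{n-1}$. This follows by scaling if all its indices lie in $J$, and from $\sum_{j\in J}a_j\le n-1$ otherwise. Since $n<3$, the energy decreases, a contradiction. So the minimizer is the positive solution with masses $m$.

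**Case II.** Suppose $\mathcal C(m)=1$. Rearrange a maximizing sequence for (4) and dilate it so that $K=1$. Its limit is a nonzero minimizer of $E\ge0$ on $\mathcal M$.

For any nonzero minimizer $u\ge0$, the components in $J$ vanish as before. If $J\ne\emptyset$, connectedness gives a $j\in J$ with $V_j\not\equiv0$. By binding, a suitable small $u_j$ lowers the energy. Thus $u$ is a positive solution with masses $m$.

Conversely, let a positive solution have masses $m$. By Section 4, it agrees up to symmetries with the one just constructed for $m/\mathcal C(m)$. Hence $\mathcal C(m)=1$.

**Case III.** If $\mathcal C(m)<1$, then $E$ is coercive at masses $m$. The compact embedding gives a positive minimizer.

Suppose instead that a positive solution exists and $\mathcal C(m)\ge1$. Let $u^t$ be its branch from Section 4, and choose $t_0\in[0,1)$ with $(1-t_0)\mathcal C(m)=1$. For $t>t_0$, uniqueness shows that $u^t$ minimizes $E_t$ at masses $m$. By continuity, $u^{t_0}$ minimizes $E_{t_0}$. But
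$$E_{t_0}(u^{t_0})\ge\sum_i\int U_i\rho_i>0,$$
whereas concentrating the untrapped solution for $G_{t_0}$ makes $E_{t_0}$ tend to $0$. This is a contradiction.

**Complex minimizers.** In each case, if $v$ is a minimizer (nonzero in case II), then so is $(|v_i|)_i$. The latter is therefore the positive solution. Equality in $|\nabla|v_i||\le|\nabla v_i|$ forces constant phases.

**Stability.** In cases I and III, (1) is locally well posed in $X$ and conserves energy and masses, by the standard theory [Ca]. We use the Lyapunov method of [GSS], with the conserved $C^2$ functional
$$\mathcal S(v)=E(v)+\sum\lambda_i\|v_i\|_2^2+\Gamma\sum(\|v_i\|_2^2-m_i)^2.$$
Its quadratic part at $u$, in the direction $\xi+i\eta$, is
$$Q(\xi)+4\Gamma\sum\langle u_i,\xi_i\rangle^2+\sum\langle(\mathcal H_i-V_i)\eta_i,\eta_i\rangle.$$
Each $\mathcal H_i-V_i$ is nonnegative, with kernel $\mathbb Ru_i$.

For large $\Gamma$, this form is coercive on the $X$-orthogonal complement of $T_u\mathcal O$. Otherwise there are unit vectors in that complement on which the form with $\Gamma=n$ is at most $1/n$. Any weak limit has $\xi\in\mathcal T$, and so vanishes by Proposition 7. But the form with $\Gamma=0$ is the sum of a coercive form and a weakly continuous one, which gives a contradiction.

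Taylor expansion at the nearest point of $\mathcal O$ now shows that $\mathcal S(v)-\mathcal S(u)$ is comparable to $\operatorname{dist}_X(v,\mathcal O)^2$ near $\mathcal O$. Conservation of $\mathcal S$ gives (3). Theorems 1–3 are proved. ∎

## 6. The NLS–KdV system

We use the following results from [AB, Theorems 1.1 and 1.2].

* Minimizers of $E$ with masses $m_1,m_2>0$ exist. They are positive solutions, up to a constant phase in $\phi$.
* The set $\mathcal F$ is nonempty, compact modulo translations, and stable under (5).
* Elements of $\mathcal F$ solve the Euler–Lagrange equations. They have the form $(e^{i(\theta-bx)}\phi,\psi)$, where $b=(P-\|\psi\|_2^2)/m_1$ and the real pair $(\phi,\psi)$ minimizes $E$ at its own masses.

Theorem 4(a) follows from the first statement and Sections 3 and 4.

For (b), note that $\psi\ne0$, since its equation contains the source $\frac\alpha2\phi^2$. The orbits in $\mathcal F$ therefore correspond to the compact set $\mathcal Z$ of even positive minimizers of
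$$\tilde E(\phi,\psi)=E(\phi,\psi)+\frac{(P-\|\psi\|_2^2)^2}{m_1}\qquad\text{subject to }\|\phi\|_2^2=m_1.$$
These solve (2) with $\lambda_2=2(\|\psi\|_2^2-P)/m_1$. We show that $\mathcal Z$ is finite.

**Step 1.** *Let $\xi\in\mathcal T$ be even, with $L\xi=-(\delta\lambda_1\,\phi,0)$. Then $\xi=0$.*

If $6\alpha\ge\tau_2$, this follows from Proposition 7. Suppose $\tau_1=0$. Then $L(2u+xu')=-2(\lambda_iu_i)_i$. Pairing with $\xi$ gives $\frac32m_1\delta\lambda_1=0$, so $L\xi=0$.

We use a Wronskian argument in the spirit of [Lo]. On $x>0$ write $\xi=(\phi'z_1,\psi'z_2)$, and put $B=\alpha\phi\phi'\psi'>0$. From $L\xi=Lu'=0$ and decay at infinity,
$$J:=\phi'^2z_1'=-\psi'^2z_2',\qquad J'=B(z_1-z_2).$$
Thus
$$(JJ'/B)'=J'^2/B+(\phi'^{-2}+\psi'^{-2})J^2\ge0.$$
Since $J\to0$ at infinity, $JJ'$ is nowhere positive. After changing the sign of $\xi$ if necessary, we have $J\ge0$ and $J'\le0$.

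So $z_1$ is nondecreasing, $z_2$ is nonincreasing, and $z_1\le z_2$. Hence either $z_1\le0$ everywhere or $z_2>0$ everywhere. One component of $\xi$ therefore has a fixed sign, and it vanishes because $\xi\in\mathcal T$. The equation then forces the other component to vanish.

**Step 2: an analytic formulation.** Since $q$ need not be an integer, write $\phi=e^y$. Let $\mathcal Y$ be the Banach space of even $C^2$ functions with norm $|y(0)|+\|y'\|_\infty+\|y''\|_\infty$.

By (7), $k_1=-y'$ is increasing; this holds for every $\alpha>0$. The equation $k_1'=k_1^2-\lambda_1+V_1$ then shows that $k_1\uparrow\sqrt{\lambda_1}$. So $y\in\mathcal Y$. Convergence in $\mathcal Z$ gives convergence of $\lambda$, convergence in $H^2$, and locally uniform convergence of $k_1$. By monotonicity the last convergence is uniform, so $y$ converges in $\mathcal Y$.

The constrained Euler–Lagrange equations are $\mathcal G(y,\psi,\lambda_1)=0$, where
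$$\mathcal G=\Big(y''+y'^2-\lambda_1+\tau_1e^{qy}+\alpha\psi,\ \ \int e^{2y}-m_1,\ \ -\psi''+\lambda_2(\psi)\psi-\tfrac{\tau_2}2\psi^2-\tfrac\alpha2e^{2y}\Big).$$
Near each point of $\mathcal Z$, this is an analytic map from $\mathcal Y\times H^2\times\mathbb R$ to $C_b\times\mathbb R\times L^2$, all functions being even. Indeed, $e^y$ decays exponentially, while elements of $\mathcal Y$ grow at most linearly.

The derivative of $\mathcal G$ is a compact perturbation of
$$(w,\xi_2,\delta\lambda_1)\mapsto\Big(w''-2k_1w'-\delta\lambda_1+\alpha\xi_2,\ \ 2\int\phi^2w,\ \ -\xi_2''+\lambda_2\xi_2\Big).$$
This triangular map is invertible. The equation $w''-2k_1w'=F+\delta\lambda_1$ has on $x\ge0$ the unique bounded solution
$$w'=-\phi^{-2}\int_x^\infty\phi^2(F+\delta\lambda_1).$$
The condition $w'(0)=0$ determines $\delta\lambda_1$, and the second component determines $w(0)$. Thus $D\mathcal G$ is Fredholm of index zero.

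**Step 3: finiteness.** Apply Step 1 with $\xi_1=\phi w$. It shows that the differential of $m_2=\|\psi\|_2^2$ is injective on $\ker D\mathcal G$. If this kernel is trivial, the solution is isolated.

Otherwise the kernel is one-dimensional. Lyapunov–Schmidt reduction places all nearby zeros of $\mathcal G$ on an analytic arc parametrized by $m_2$, where they are the zeros of one analytic function. So either the solution is isolated, or the whole arc consists of constrained critical points. In the second case $\tilde E$ is constant on the arc, and the arc lies in $\mathcal Z$.

Consequently $m_2$ cannot attain a maximum on the compact set of non-isolated points of $\mathcal Z$. That set is empty, and $\mathcal Z$ is finite.

Distinct orbits have positive distance from one another, and solutions of (5) are continuous in time. Stability of $\mathcal F$ therefore implies stability of each of its orbits. ∎

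## 7. Proof of Theorem 5

The idea is that, as $m_1$ grows, $\psi$ jumps from a narrow soliton to a wide, low profile.

Minimize $E$ on $\mathcal M$ with $m=(m_1,1)$, and call the minimum $I$. Let $-j<0$ be the minimum when $\phi=0$, so that $I\le-j$. As in Section 5, even decreasing minimizers exist, and a component with less than full mass must vanish. Now $\psi=0$ contradicts $I<0$, and $\phi=0$ contradicts binding. So these minimizers are positive and have full masses.

If $m_1^n\to m_1>0$, corresponding minimizers have a subsequence converging locally uniformly to a minimizer for $m_1$. This follows from the same compactness and lower semicontinuity.

For such a minimizer put
$$\sigma=\alpha m_1^{1-r/4},\quad K_1=\int\phi'^2,\quad\mathcal N=\beta\int\psi^3,\quad\mathcal D=\alpha\int\phi^2\psi^r,\quad M=\psi(0).$$
Hölder's inequality and $\|\phi\|_\infty^2\le\sqrt{m_1K_1}$ give $\mathcal D\le\sigma K_1^{r/4}$. The inequality $I\le-j$ gives $K_1\le\mathcal D$. Hence
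$$K_1\le\mathcal D\le\sigma^{4/(4-r)},\qquad\delta:=\alpha\|\phi\|_\infty^2\le\sigma m_1^{(r-2)/4}K_1^{1/2}. \tag{18}$$
We vary $m_1$ so that $\sigma$ ranges over a fixed interval $[\sigma_0,\sigma_1]\subset(0,\infty)$, chosen below independently of $\alpha$. As $\alpha\to0$, we have $m_1\to\infty$ and $\delta\to0$, uniformly on this interval.

The equation for $\psi$ is
$$-\psi''+\lambda_2\psi=\tfrac32\beta\psi^2+\tfrac r2\alpha\phi^2\psi^{r-1}.$$
Test it with $\psi$ and use the virial identity $4\int(\phi'^2+\psi'^2)=\mathcal N+r\mathcal D$. This gives $\lambda_2\ge(\mathcal N+\mathcal D)/4\ge|I|/4$. Evaluating the equation at $0$, we find
$$\frac j4\le\frac{|I|}4\le\lambda_2\le\frac32\beta M+\delta M^{r-2}. \tag{19}$$
Let $\varepsilon=j/(12\beta)$, and take $\alpha$ so small that $\delta\varepsilon^{r-2}<j/8$. By (19), **no minimizer has $M=\varepsilon$.**

Choose $\sigma_0$ with $\sigma_0^{4/(4-r)}=j/2$. At $\sigma=\sigma_0$, (18) gives $\beta M\ge\mathcal N\ge j-\mathcal D\ge j/2$. So $M>\varepsilon$ there.

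Now consider any minimizer with $M>\varepsilon$. On $\{\psi>\varepsilon\}$ we have $-\psi''\le\frac32\beta\psi^2$, and hence $|\psi'|\le\beta$. Since $\|\psi\|_2=1$, it follows that $M^3\le\varepsilon^3+\frac32\beta$. Then (19) bounds $|I|$ by a constant depending only on $\beta$.

On the other hand, let $\varphi$ be a normalized Gaussian and take the trial functions
$$\psi=m_1^{-1/4}\varphi(x/\sqrt{m_1}),\qquad\phi=\sqrt{m_1}\,\psi.$$
They give $I\le C-c\sigma$ for $m_1\ge1$. So for $\sigma_1$ large enough, every minimizer at $\sigma=\sigma_1$ has $M<\varepsilon$.

The values of $\sigma$ admitting a minimizer with $M>\varepsilon$, and those admitting one with $M<\varepsilon$, thus form two nonempty closed sets that cover $[\sigma_0,\sigma_1]$. They must intersect, and at a common value there are two distinct minimizers. ∎
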